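\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{\bf Hilbert schemes of points on singular toric varieties:\\
growth formula and the conifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\con}{\mathrm{con}}

\begin{document}
\maketitle

\begin{abstract}
We determine the growth of the Euler characteristics of the Hilbert schemes of points on an arbitrary affine toric variety $Y$ of dimension $d\ge 3$ with a torus fixed point. We show that $\log\chi(\Hilb^n(Y))$ is asymptotic to $dV^{1/d}n^{1-1/d}$, where $V$ is the covolume of a convex set, and that this set is the limit shape of a random monomial ideal. For the conifold, $V$ is an integral of the free energy of square ice in an electric field. By relating the Hilbert scheme to its non-commutative counterpart, we also obtain a product formula for a weighted Euler characteristic, and an explicit upper bound for $V$.
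\end{abstract}

\section{Introduction}
This paper concerns the Euler characteristics of Hilbert schemes of points on singular varieties of dimension at least three. We give their logarithmic asymptotics for all toric singularities, and examine the 3-fold node in detail.

\subsection{Motivation}
For a complex variety $Y$, consider the series
\[
Z_Y(q)=\sum_{n\ge0}\chi(\Hilb^n(Y))q^n .
\]
If $Y$ is a smooth surface or 3-fold, it is an infinite product~\cite{Got}, \cite{Che}. In particular
\[
Z_{\CC^3}(q)=\prod_{k\ge1}(1-q^k)^{-k},
\]
and a theorem of Wright~\cite{Wri} gives
\begin{align}\label{wright}
\log\chi(\Hilb^n(\CC^3))\sim 3\left(\frac{\zeta(3)}{4}\right)^{1/3}n^{2/3}.
\end{align}
As Gyenge, N\'emethi and Szendr\H{o}i point out~\cite{GNS}, the singular case is much less understood. There are formulas for plane curve singularities~\cite{OS}, \cite{Mau} and for Du Val singularities~\cite{GNS}, \cite{Nak}. We know of no counterpart of (\ref{wright}) for the 3-fold node, or for other singular toric 3-folds.

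In higher dimensions the question arises already for $\CC^d$, where one counts solid partitions and their analogues. The logarithm of their number has order $n^{1-1/d}$ by~\cite{BPA}. The lower and upper limits of the ratio are estimated in~\cite{Yel}, \cite{Oga}, and the case $d=4$ is studied numerically in~\cite{DG}. We do not know an earlier proof that the two limits agree.

\subsection{Toric varieties and height functions}\label{subsec:toric}
Let $M$ be a lattice of rank $d=r+1\ge3$, and let $C\subset M_{\RR}$ be a strictly convex rational polyhedral cone of dimension $d$. We set
\[
P=C\cap M,\qquad Y=\Spec\CC[P].
\]
Choose an identification $M=\ZZ^r\oplus\ZZ$ such that $(0,1)\in\Int C$. Then
\[
C=\{(x,t): t\ge g(x)\},\qquad g(x)=\max_{s\in\Delta}s\cdot x,
\]
for a rational polytope $\Delta\subset\RR^r$ with non-empty interior. We write $G(x)=\lceil g(x)\rceil$.

\begin{defi}
A \emph{height function} on $A\subset\ZZ^r$ is a map $h\colon A\to\ZZ$ with
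\begin{align}\label{height}
h(x)-h(y)\le G(x-y)\qquad (x,y\in A).
\end{align}
\end{defi}

Let $B_N=\{0,\dots,N-1\}^r$. The \emph{free energy} of $Y$ is the function of $u\in\RR^r$ given by
\begin{align}\label{free}
f(u)=\lim_{N\to\infty}\frac1{N^r}\log\sum_{h}
\exp\Bigl(\sum_{i=1}^r u_i\sum_{x,\,x+e_i\in B_N}\bigl(h(x+e_i)-h(x)\bigr)\Bigr),
\end{align}
where $h$ runs over the height functions on $B_N$ with $h(0)=0$. We will see that the limit exists, that $f$ is convex, and that $f\ge g$. We set
\[
W_Y=\{(u,t):t\ge f(u)\},\qquad
V_Y=\vol(C\setminus W_Y)=\int_{\RR^r}(f-g)\,du .
\]

\subsection{Main result}
We identify a monomial ideal of $\CC[P]$ with its set of exponents $I\subset P$.

\begin{thm}\label{thm:main}
We have $0<V_Y<\infty$, and the following hold.

(i) We have
\[
\lim_{n\to\infty}\frac{\log\chi(\Hilb^n(Y))}{n^{1-1/d}}=d\,V_Y^{1/d}.
\]

(ii) Let $I_n$ be a uniformly random monomial ideal of colength $n$. Then $(V_Y/n)^{1/d}(I_n+C)$ converges to $W_Y$ in probability. Here both sets are epigraphs over $\RR^r$, and convergence means locally uniform convergence of the corresponding functions.
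\end{thm}

By (ii), the set $W_Y$ depends only on $(M,C)$, and it is preserved by every automorphism of this pair. For $Y=\CC^d$, part (i) shows that the growth constant of higher dimensional partitions exists. Comparison with (\ref{wright}) gives $V_{\CC^3}=\zeta(3)/4$.

Next let $Y_{\con}=(xy=zw)\subset\CC^4$ be the conifold. Its height functions are those of the six-vertex model with all weights equal to one, that is, of square ice~\cite{Lie}. So (\ref{free}) is the free energy $f_{\rm ice}$ of square ice in an electric field, with free boundary conditions. In Section~\ref{sec:con} we define a constructible function $\tau\ge0$ on $\Hilb^n(Y_{\con})$, which vanishes on subschemes disjoint from the node.

\begin{thm}\label{thm:con}
We have
\begin{align}\label{product}
\sum_{n\ge0}q^n\int_{\Hilb^n(Y_{\con})}2^{\tau}\,d\chi
=\prod_{k\ge1}\left(\frac{1+q^k}{1-q^k}\right)^{2k}.
\end{align}
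Without the weight, we have $\log\chi(\Hilb^n(Y_{\con}))\sim3V_{\con}^{1/3}n^{2/3}$, where
\begin{align}\label{Vcon}
V_{\con}=\int_{\RR^2}\bigl(f_{\rm ice}(u)-\max(u_1,0)-\max(u_2,0)\bigr)\,du .
\end{align}
This constant satisfies
\begin{align}\label{bounds}
\frac13\zeta(3)\le V_{\con}\le\frac78\zeta(3).
\end{align}
\end{thm}

In particular the growth constant of a node is strictly larger than that of a smooth point. We do not obtain a closed formula for the series $Z_{Y_{\con}}$, and we do not evaluate the integral (\ref{Vcon}).

\subsection{Outline of the proof}
Theorem~\ref{thm:main} is a Wulff construction. For plane partitions this was carried out by Cerf and Kenyon~\cite{CK}; see also Shlosman~\cite{Shl} for the form of the variational problem, and~\cite{KOS} for dimer models. Those models are exactly solvable. We use instead the gluing method for Lipschitz height functions, due to Cohn, Kenyon and Propp~\cite{CKP} and developed in great generality by Sheffield~\cite{She}. The local estimates of Section~\ref{sec:entropy} are versions of their variational principle, and we prove them in the form we need.

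Two further points have to be dealt with. A monomial ideal can spread far along the faces of $C$, and we show that its distant part carries negligible entropy. Also the variational problem has to be solved on an unbounded domain, with no formula for the entropy. We do this by an integration by parts, which needs neither smoothness nor concavity of the entropy.

For the conifold, we pass to the framed modules over its non-commutative resolution~\cite{Sz}. Forgetting the second vertex of the quiver maps their moduli space onto the Hilbert scheme. The same device is used for Du Val singularities in~\cite{GNS}, \cite{Nak}. In our case the fibers are Grassmannians, and they produce the weight $2^{\tau}$. Combinatorially this is the relation between domino tilings and the $2$-enumeration of ice configurations~\cite{EKLP}.

\subsection{Content of the paper}
Section~\ref{sec:pre} translates monomial ideals into height functions. Section~\ref{sec:entropy} contains the local counting estimates. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:con} in Section~\ref{sec:con}. The estimate for the distant part of an ideal is postponed to Section~\ref{sec:tech}.

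\subsection{Notation and convention}
We write $p(n)=\chi(\Hilb^n(Y))$ and $\NN=\{0,1,2,\dots\}$. The sup norm on $\RR^r$ is denoted by $|x|$. Cubes are closed, with sides parallel to the axes. We fix an integer $K$ with $g(x)\le K|x|$. Thus a height function is $K$-Lipschitz, and its value at one point leaves at most $2K+1$ choices at an adjacent point. We put $k_0=\log(2K+1)$. An order ideal of a poset is a subset closed under passing to smaller elements.

\section{Preliminaries}\label{sec:pre}
\subsection{Monomial ideals}
\begin{lem}\label{lem:mono}
The number $p(n)$ equals the number of monomial ideals of colength $n$. These correspond bijectively to the height functions $h$ on $\ZZ^r$ with
\begin{align}\label{colength}
h\ge G,\qquad \sum_{x\in\ZZ^r}(h(x)-G(x))=n.
\end{align}
Moreover $p(n)\le p(n+1)$.
\end{lem}
\begin{proof}
The weight spaces of $\CC[P]$ are one-dimensional. So the torus fixed points of $\Hilb^n(Y)$ are the monomial ideals, and the first claim follows. Since $(0,1)\in P$, a monomial ideal of finite colength has the form $I=\{(x,t)\in M:t\ge h(x)\}$. The condition $I+P\subset I$ reads $h(y+z)\le h(y)+G(z)$, which is (\ref{height}).

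For the last claim, fix an extremal ray of $C$, and remove from $I$ its smallest element on this ray. As the ray is a face of $C$, the result is an ideal. This operation is injective.
\end{proof}

We call $H\colon\RR^r\to\RR$ \emph{admissible} if $H(u)-H(u')\le g(u-u')$ for all $u,u'$. Such a function is Lipschitz, and $\nabla H\in\Delta$ wherever it is differentiable. For $L>0$, the function
\[
H_L(x)=\lceil LH(x/L)\rceil
\]
is a height function on $\ZZ^r$. Conversely, for a height function $h$ on $A\neq\emptyset$, the function
\begin{align}\label{bar}
\bar h(u)=\inf_{y\in A}\bigl(h(y)+g(u-y)\bigr)
\end{align}
is admissible, and $h-1\le\bar h\le h$ on $A$. If $h$ corresponds to an ideal $I$, then $\bar h\ge g$, and the epigraph of $\bar h$ is $I+C$.

\subsection{Gluing of height functions}
\begin{lem}\label{lem:ext}
(i) A height function on a non-empty finite set extends to $\ZZ^r$.

(ii) There is $\rho\ge1$ with the following property. A map $h\colon\ZZ^r\to\ZZ$ which satisfies (\ref{height}) whenever $|x-y|\le\rho$ is a height function.
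\end{lem}
\begin{proof}
(i) The function $G$ is subadditive and $G(0)=0$. Hence $x\mapsto\min_{y}(h(y)+G(x-y))$ is an extension.

(ii) Take finitely many generators $(z_j,t_j)$ of the semigroup $P$, and let $\rho=\max|z_j|$. The set $\{(x,t)\in M:t\ge h(x)\}$ is stable under adding each generator, hence under adding $P$.
\end{proof}

For $s\in\Int\Delta$, there is $\kappa(s)>0$ with $g(x)\ge s\cdot x+\kappa(s)|x|$. Given a translate $B$ of $B_N$ and $a\ge0$, let $B(s,a)$ be the set of points of $B$ at distance more than $\rho+2a/\kappa(s)$ from $\ZZ^r\setminus B$.

\begin{lem}\label{lem:glue}
Let $\ell$ be an affine function of slope $s\in\Int\Delta$. Let $h_0$ and $h$ be height functions on $\ZZ^r$ and on $B$ respectively, both within $a$ of $\ell$ on $B$. Then there is a height function on $\ZZ^r$ which equals $h$ on $B(s,a)$, equals $h_0$ outside $B$, and differs from $h_0$ by at most $2KN$.
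\end{lem}
\begin{proof}
Let $A$ be the set of points of $B$ at distance at most $\rho$ from $\ZZ^r\setminus B$. For $x\in B(s,a)$ and $y\in A$, we have $\kappa(s)|x-y|\ge2a$. Therefore
\[
h(x)-h_0(y)\le s\cdot(x-y)+2a\le g(x-y),
\]
and in the same way $h_0(y)-h(x)\le g(y-x)$. So $h|_{B(s,a)}$ and $h_0|_A$ together form a height function. We extend it to $B$ by Lemma~\ref{lem:ext}~(i), and by $h_0$ outside $B$.

Two points at distance at most $\rho$ lie both in $B$, or both in $A\cup(\ZZ^r\setminus B)$. Hence Lemma~\ref{lem:ext}~(ii) shows that we obtain a height function. The last claim holds because it agrees with $h_0$ on $A\neq\emptyset$.
\end{proof}

\section{Entropy and free energy}\label{sec:entropy}
\subsection{Entropy of a slope}
For $s\in\Delta$ and $\delta>0$, let $\Omega_N(s,\delta)$ be the set of height functions on $B_N$ with $|h(x)-s\cdot x|\le\delta N$ for all $x$. We define
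\[
\sigma_\delta(s)=\limsup_{N\to\infty}N^{-r}\log\#\Omega_N(s,\delta),\qquad
\sigma(s)=\inf_{\delta>0}\sigma_\delta(s).
\]
Since $\lceil s\cdot x\rceil$ is a height function, we have $0\le\sigma\le k_0$.

\begin{lem}\label{lem:sigma}
The function $\sigma$ is upper semicontinuous, and it vanishes on $\partial\Delta$.
\end{lem}
\begin{proof}
If $r|s'-s|\le\delta$, then $\Omega_N(s',\delta)\subset\Omega_N(s,2\delta)$. This gives the first claim.

Let $s\in\partial\Delta$. As $\Delta$ is rational, there is $0\neq w\in\ZZ^r$ with $s\cdot w=g(w)\in\ZZ$. Divide $B_N$ into maximal progressions of step $w$. Their number is at most $m_1=r|w|N^{r-1}$. For $h\in\Omega_N(s,\delta)$, the integers
\[
g(w)-h(x+w)+h(x)
\]
are non-negative, and their sum along each progression is at most $2\delta N$. These integers and the initial values on the progressions determine $h$. Setting $m_2=\lfloor2\delta Nm_1\rfloor$, we obtain
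\[
\#\Omega_N(s,\delta)\le(2\delta N+1)^{m_1}\binom{N^r+m_2}{m_2}.
\]
Hence $\sigma_\delta(s)\to0$ as $\delta\to0$.
\end{proof}

From now on we define $f$ by
\begin{align}\label{legendre}
f(u)=\max_{s\in\Delta}\bigl(\sigma(s)+s\cdot u\bigr).
\end{align}
The maximum exists by Lemma~\ref{lem:sigma}. The agreement with (\ref{free}) is checked in Proposition~\ref{prop:free}.

\begin{lem}\label{lem:f}
(i) The function $f$ is convex and admissible. We have $f\ge g$, and $f(u)-g(u)\to0$ as $|u|\to\infty$.

(ii) If $f$ is differentiable at $u$, then $\nabla f(u)$ is the only point at which the maximum (\ref{legendre}) is attained.
\end{lem}
\begin{proof}
A maximizer in (\ref{legendre}) is a subgradient of $f$, which gives (ii). In (i), only the last claim needs an argument. Take $|u_j|\to\infty$ and maximizers $s_j$. We may assume that $s_j\to s$. Since $g(u_j)-s_j\cdot u_j\le\sigma(s_j)\le k_0$, we have $s\in\partial\Delta$. Then Lemma~\ref{lem:sigma} shows $f(u_j)-g(u_j)\le\sigma(s_j)\to0$.
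\end{proof}

\subsection{Local estimates}
For an admissible $H$ and a measurable $U\subset\RR^r$, we set
\[
J_U(H)=\int_U\sigma(\nabla H)\,du .
\]
We call $u$ a \emph{regular point} of $H$ if $H$ is differentiable at $u$ and $u$ is a Lebesgue point of $\sigma(\nabla H)$. Almost every point is regular.

\begin{prop}\label{prop:upper}
Let $H$ be admissible, $Q$ a cube and $\eta>0$. There is $\delta>0$ such that, for $L\gg0$, the number of height functions $h$ on $LQ\cap\ZZ^r$ with $|h(x)-LH(x/L)|\le\delta L$ for all $x$ is at most $\exp(L^r(J_Q(H)+\eta))$.
\end{prop}
\begin{proof}
Fix $0<\alpha<\vol Q$. For a regular point $u\in\Int Q$ with $s=\nabla H(u)$, choose $\delta_u>0$ with $\sigma_{\delta_u}(s)<\sigma(s)+\alpha$. Every cube $Q'$ with center $u$ and sufficiently small side $b$ satisfies
\[
\sup_{y\in Q'}|H(y)-H(u)-s\cdot(y-u)|\le\frac{\delta_ub}{4},\qquad
\sigma(s)b^r\le J_{Q'}(H)+\alpha b^r.
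\]
By the Vitali covering theorem, finitely many disjoint such cubes $Q_i\subset Q$ cover $Q$ up to volume less than $\alpha$. Let $s_i,\delta_i,b_i$ be their data, and put $\delta=\min_i\delta_ib_i/4$.

The cube $LQ_i$ contains a translate of $B_{N_i}$, where $N_i=\lfloor Lb_i\rfloor$. On it, $h$ is within $\delta_ib_iL/2$ of an affine function of slope $s_i$ which does not depend on $h$. After translating and subtracting a fixed integer, the restriction of $h$ therefore lies in $\Omega_{N_i}(s_i,\delta_i)$ for $L\gg0$.

At most $2\alpha L^r$ points of $LQ\cap\ZZ^r$ remain. We can order them so that each is adjacent to a point where $h$ is already chosen. So the logarithm of the number of functions $h$ is at most
\[
\sum_i(\sigma(s_i)+\alpha)N_i^r+2\alpha k_0L^r
\le L^r\bigl(J_Q(H)+2\alpha\vol Q+2\alpha k_0\bigr).
\]
It remains to take $\alpha$ small.
\end{proof}

\begin{prop}\label{prop:lower}
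Let $H$ be convex and admissible, $U$ a bounded open set and $\eta>0$. There are a compact set $U'\subset U$ and a constant $c$ with the following property. For $L\gg0$, at least $\exp(L^r(J_U(H)-\eta))$ height functions on $\ZZ^r$ agree with $H_L$ outside $LU'$ and are within $c$ of $H_L$ everywhere.
\end{prop}
\begin{proof}
Let $E$ be the set of regular points $u\in U$ with $\nabla H(u)\in\Int\Delta$. By Lemma~\ref{lem:sigma}, we have $J_U(H)=J_E(H)$.

Fix $0<\alpha<k_0$, and take $u\in E$ with $s=\nabla H(u)$. We first choose $\delta$ small and then $N$ large, so that $B'=B_N(s,\delta N+1)$ satisfies
\[
k_0\,\#(B_N\setminus B')\le\alpha N^r,\qquad
\#\Omega_N(s,\delta)\ge e^{(\sigma(s)-\alpha)N^r}.
\]
The second condition holds for infinitely many $N$, since $\sigma_\delta\ge\sigma$. It follows that the elements of $\Omega_N(s,\delta)$ have at least $e^{(\sigma(s)-2\alpha)N^r}$ different restrictions to $B'$.

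As $H$ is convex and differentiable at $u$, its subgradients at points near $u$ are near $s$. So every sufficiently small cube $Q'\subset U$ with center $u$ satisfies
\begin{align}\label{flat}
|H(y)-H(y')-s\cdot(y-y')|\le\delta|y-y'|\qquad(y,y'\in Q'),
\end{align}
as well as $J_{Q'}(H)\le(\sigma(s)+\alpha)\vol Q'$.

Let $B=x_0+B_N$ be contained in $LQ'$, and put $\ell(x)=H_L(x_0)+s\cdot(x-x_0)$. By (\ref{flat}), the function $H_L$ is within $\delta N+1$ of $\ell$ on $B$. The same is true for $H_L(x_0)+h(x-x_0)$, for each $h\in\Omega_N(s,\delta)$. Thus Lemma~\ref{lem:glue} gives at least $e^{(\sigma(s)-2\alpha)N^r}$ ways to modify $H_L$ inside $B$. The lemma can be applied successively to disjoint boxes, because each application changes the function in one box only.

Now choose finitely many disjoint cubes $Q_i$ as above, with data $s_i,N_i$, which cover $E$ up to volume $\alpha$. Let $U'$ be their union, and let $c$ be an upper bound for the numbers $2KN_i$. We pack $LQ_i$ with $(1+o(1))L^r\vol(Q_i)/N_i^r$ disjoint translates of $B_{N_i}$, and modify $H_L$ in each of them. The logarithm of the number of resulting functions, divided by $L^r$, is at least
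\[
\sum_i(\sigma(s_i)-2\alpha)\vol Q_i-o(1)
\ge J_U(H)-\alpha k_0-3\alpha\vol U-o(1).
\]
Taking $\alpha$ small, we obtain the result.
\end{proof}

\begin{prop}\label{prop:free}
The limit (\ref{free}) exists, and it is given by (\ref{legendre}).
\end{prop}
\begin{proof}
Let $Q=[0,1]^r$, and fix $u$. The exponent in (\ref{free}) telescopes to a sum over the boundary of $B_N$. Hence, if $h$ is within $\delta N$ of $NH(x/N)$ for an admissible $H$, the exponent equals
\[
N^r\Bigl(\int_Qu\cdot\nabla H+O(\delta)+o(1)\Bigr).
\]
By (\ref{bar}), every $h$ in the sum is within $1$ of $NH(x/N)$ for some admissible $H$ with $|H(0)|\le1$. The restrictions of these functions to $Q$ form a compact set. We cover it by finitely many small neighborhoods as in Proposition~\ref{prop:upper}. This bounds the upper limit in (\ref{free}) by
\[
\sup_H\int_Q\bigl(\sigma(\nabla H)+u\cdot\nabla H\bigr)\le f(u).
\]
For the lower limit, apply Proposition~\ref{prop:lower} to $U=\Int Q$ and $H(y)=s\cdot y$, where $s$ is a maximizer in (\ref{legendre}).
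\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We will use the following lemma, which is proved in Section~\ref{sec:tech}.

\begin{lem}\label{lem:tail}
Put $L=n^{1/d}$.

(i) We have $0<\limsup_{n\to\infty}L^{-r}\log p(n)<\infty$.

(ii) For each $\eta>0$ there is $R>0$ such that, for $n\gg0$, the height functions satisfying (\ref{colength}) have at most $\exp(\eta L^r)$ different restrictions to $\{|x|>RL\}$.
\end{lem}

We write $V=V_Y$, which a priori lies in $[0,\infty]$. The proof of Theorem~\ref{thm:main} is divided into three steps.

\begin{step}\label{step1}
\emph{We have $\liminf n^{-r/d}\log p(n)\ge dV^{1/d}$. In particular $V<\infty$.}
\end{step}
\begin{proof}
We may assume $V>0$. For small $\beta>0$, we set
\[
H=\max(f-\beta,g),\quad\phi=H-g,\quad U=\{\phi>0\},\quad V_\beta=\int\phi\,du>0 .
\]
By Lemma~\ref{lem:f}~(i), the function $H$ is convex and admissible, and $U$ is bounded. We have $g=u\cdot\nabla g$ almost everywhere. So Lemma~\ref{lem:f}~(ii) and integration by parts give
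\[
J_U(H)=\int_U(f-u\cdot\nabla f)
=\beta\vol U+\int(\phi-u\cdot\nabla\phi)\ge dV_\beta .
\]

Consider the height functions provided by Proposition~\ref{prop:lower}, for $0<\eta<1$. Since $\phi$ has a positive minimum on $U'$, they satisfy $h\ge G$ for $L\gg0$. They equal $G$ outside $LU$, and $h(x)-G(x)=L\phi(x/L)+O(1)$. Hence they define ideals of colength $(V_\beta+o(1))L^d$.

Take $L=((1-\eta)n/V_\beta)^{1/d}$. For $n\gg0$ all these colengths are at most $n$. As $p$ is non-decreasing, we obtain
\[
(n+1)p(n)\ge\exp\bigl(L^r(dV_\beta-\eta)\bigr).
\]
We let $n\to\infty$, then $\eta\to0$, and then $\beta\to0$. Since $V_\beta$ increases to $V$, the inequality follows. The finiteness of $V$ is then a consequence of Lemma~\ref{lem:tail}~(i).
\end{proof}

Let $\kK$ be the set of admissible functions $H\ge g$ with $\int(H-g)\le1$. These conditions bound $H(0)$, because $H-g$ is $2K$-Lipschitz. So $\kK$ is compact for the topology of locally uniform convergence. We write $J=J_{\RR^r}$.

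\begin{step}\label{step2}
\emph{For $H\in\kK$, we have $J(H)\le dV^{1/d}$. If $V>0$, equality implies that $H$ is the function}
\[
H_*(u)=V^{-1/d}f(V^{1/d}u).
\]
\end{step}
\begin{proof}
Put $\phi=H-g$, and take $\lambda>0$. By (\ref{legendre}), the function
\[
D(u)=f(\lambda u)-\lambda u\cdot\nabla H(u)-\sigma(\nabla H(u))
\]
is non-negative. For $Q=[-R,R]^r$, we have
\begin{align*}
J_Q(H)+\int_QD
&=\int_Q(f-g)(\lambda u)\,du-\lambda\int_Qu\cdot\nabla\phi\\
&=\int_Q(f-g)(\lambda u)\,du+\lambda r\int_Q\phi-\lambda R\int_{\partial Q}\phi\\
&\le\lambda^{-r}V+\lambda r .
\end{align*}
We let $R\to\infty$. If $V=0$, we then let $\lambda\to0$. If $V>0$, we take $\lambda=V^{1/d}$, and obtain
\[
J(H)+\int D\le dV^{1/d}.
\]
In the case of equality $J(H)=dV^{1/d}$, we have $D=0$ almost everywhere. By Lemma~\ref{lem:f}~(ii), this gives $\nabla H=\nabla H_*$ almost everywhere. So $H-H_*$ is constant. It is integrable, hence zero.
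\end{proof}

\begin{step}
\emph{Theorem~\ref{thm:main} holds.}
\end{step}
\begin{proof}
Put $L=n^{1/d}$. For $h$ satisfying (\ref{colength}), we set $\hat h(u)=\bar h(Lu)/L$. This is an admissible function with $\hat h\ge g$. The function $h-G$ is non-negative and $2K$-Lipschitz with sum $L^d$, so $h(0)=O(L)$. Therefore any sequence of functions $\hat h$ with $n\to\infty$ has a locally uniformly convergent subsequence. Comparing Riemann sums on each cube with (\ref{colength}), we see that its limit lies in $\kK$.

Take $H\in\kK$ and $\eta>0$. We choose $R$ as in Lemma~\ref{lem:tail}~(ii), and apply Proposition~\ref{prop:upper} to $Q=[-R,R]^r$. Since $\sigma\ge0$, we obtain an open neighborhood $O_H$ of $H$ such that
\begin{align}\label{nbhd}
\#\{h:\hat h\in O_H\}\le\exp\bigl(L^r(J(H)+2\eta)\bigr)\qquad(n\gg0).
\end{align}
Finitely many $O_H$ cover $\kK$. By the previous paragraph, their union contains all $\hat h$ for $n\gg0$. So Step~\ref{step2} gives
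\[
\limsup_{n\to\infty} L^{-r}\log p(n)\le dV^{1/d}.
\]
Together with Step~\ref{step1}, this proves (i). It also shows $V>0$, by Lemma~\ref{lem:tail}~(i).

Finally let $O$ be an open neighborhood of $H_*$. For each $H\in\kK\setminus O$, Step~\ref{step2} allows us to choose $\eta$ in (\ref{nbhd}) with $J(H)+2\eta<dV^{1/d}$. Finitely many of the resulting sets $O_H$, together with $O$, cover $\kK$. Hence there is $\gamma>0$ with
\[
\#\{h:\hat h\notin O\}\le\exp\bigl(L^r(dV^{1/d}-\gamma)\bigr)\qquad(n\gg0).
\]
By (i), the proportion of such $h$ tends to zero. The epigraphs of $\hat h$ and $H_*$ are $L^{-1}(I+C)$ and $V^{-1/d}W_Y$, so (ii) follows.
\end{proof}

\section{The conifold}\label{sec:con}
In this section we prove Theorem~\ref{thm:con}. We grade $S=\CC[a_1,a_2,b_1,b_2]$ by $\deg a_i=1$ and $\deg b_i=-1$. Then $Y_{\con}=\Spec S_0$.

\subsection{Square ice}
We write a Laurent monomial of degree zero as
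\begin{align}\label{coord}
a_1^{t}\,a_2^{t-x_1-x_2}\,b_1^{t-x_1}\,b_2^{t-x_2},\qquad(x,t)\in\ZZ^2\oplus\ZZ .
\end{align}
In these coordinates $g(x)=\max(x_1,0)+\max(x_2,0)$ and $\Delta=[0,1]^2$. A map $h\colon B_N\to\ZZ$ is a height function if and only if
\[
h(x+e_i)-h(x)\in\{0,1\}
\]
for every edge of $B_N$. We regard an edge of the dual lattice as occupied when this difference is $1$. Around a unit square, the possible differences are exactly the six configurations allowed by the ice rule. The exponent in (\ref{free}) gives the weights $e^{u_1}$ and $e^{u_2}$ to the occupied edges of the two directions. Thus $f=f_{\rm ice}$, and (\ref{Vcon}) follows from Theorem~\ref{thm:main}.

\subsection{Comparison with the non-commutative Hilbert scheme}
Let $\mM_{n,m}$ be the moduli space of pairs of linear subspaces $I\subset S_0$, $I'\subset S_1$, of codimensions $n$ and $m$, such that
\[
a_iI\subset I',\qquad b_iI'\subset I\qquad(i=1,2).
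\]
The quotients $(S_0/I,S_1/I')$ are the cyclic modules over the non-commutative resolution $\operatorname{End}_{S_0}(S_0\oplus S_1)$ considered by Szendr\H{o}i~\cite{Sz}. The torus fixed points of $\mM_{n,m}$ are the pyramid partitions. Their generating series was conjectured in~\cite{Sz}. It was computed by Young, and by Nagao and Nakajima through wall-crossing.

\begin{thm}[{\cite{You}, \cite{NN}}]\label{thm:young}
We have
\[
\sum_{n,m}\chi(\mM_{n,m})q_0^nq_1^m
=\prod_{k\ge1}\frac{(1+q_0^kq_1^{k-1})^k(1+q_0^kq_1^{k+1})^k}{(1-q_0^kq_1^k)^{2k}}.
\]
\end{thm}

If $(I,I')\in\mM_{n,m}$, then $I$ is an ideal of $S_0$. So we have a map
\begin{align}\label{forget}
\coprod_m\mM_{n,m}\longrightarrow\Hilb^n(Y_{\con}).
\end{align}
For an ideal $I$ of finite colength, we define
\[
I^\sharp=\{j\in S_1:b_1j,\ b_2j\in I\},\qquad\tau(I)=\dim I^\sharp/S_1I .
\]
The module $I^\sharp/S_1I$ is killed by $I$ and by all $a_ib_j$. So $\tau(I)=0$ if the subscheme does not meet the node.

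Since $S_1I=a_1I+a_2I$, the fiber of (\ref{forget}) over $I$ consists of all linear subspaces $I'$ with $S_1I\subset I'\subset I^\sharp$. It is the disjoint union of the Grassmannians of a vector space of dimension $\tau(I)$, and its Euler characteristic is $2^{\tau(I)}$. Setting $(q_0,q_1)=(q,1)$ in Theorem~\ref{thm:young}, we obtain (\ref{product}).

\subsection{Bounds for the growth constant}
Let $F(q)$ be the series (\ref{product}). The function $\tau$ is torus invariant. So the coefficient of $q^n$ in $F$ is the sum of $2^{\tau(I)}$ over the monomial ideals of colength $n$, and it is at least $p(n)$. For $\epsilon>0$, we have
\[
\log F(e^{-\epsilon})=\sum_{j\ge1,\ j\text{ odd}}\frac{1}{j\sinh^2(j\epsilon/2)}
\le\frac{7\zeta(3)}{2\epsilon^2}.
\]
Minimizing $\epsilon n+7\zeta(3)/(2\epsilon^2)$ over $\epsilon$, we obtain
\[
\log p(n)\le3\left(\frac{7\zeta(3)}{8}\right)^{1/3}n^{2/3}
\]
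for every $n$. This gives the upper bound in (\ref{bounds}).

For the lower bound, we describe $\CC^3$ by the cone on which $t$, $t-x_1$ and $t-x_2$ are non-negative. Its function is $g_0(x)=\max(0,x_1,x_2)$, and we denote its free energy by $f_0$. Since $g_0\le g$, every height function for $\CC^3$ is a height function for $Y_{\con}$. Hence $f_0\le f_{\rm ice}$.

Consider the sector $\Sigma=\{0\ge u_1\ge u_2\}$, on which $g=g_0=0$. The set $\Sigma\times\RR$ is defined by
\[
t\le t-u_1\le t-u_2 .
\]
It is a fundamental domain for the group of order $6$ which permutes the coordinates of $\CC^3$. By (\ref{coord}), it is also a fundamental domain for the group of order $8$ generated by $a_1\leftrightarrow a_2$, $b_1\leftrightarrow b_2$ and $(a_1,a_2)\leftrightarrow(b_1,b_2)$. These groups preserve $W_{\CC^3}$ and $W_{Y_{\con}}$ respectively, by Theorem~\ref{thm:main}~(ii). Therefore
\[
V_{\con}=8\int_\Sigma f_{\rm ice}\ge8\int_\Sigma f_0=\frac86V_{\CC^3}=\frac13\zeta(3).
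\]
This completes the proof of Theorem~\ref{thm:con}.

\begin{rmk}
Listing the monomial ideals of small colength gives
\[
Z_{Y_{\con}}(q)=1+q+4q^2+10q^3+24q^4+51q^5+109q^6+\cdots .
\]
If this is written as $\prod_k(1-q^k)^{-c_k}$, the exponents begin with $1,3,6,8,9,3$. They do not suggest a product formula like (\ref{product}).
\end{rmk}

\section{Some technical lemmas}\label{sec:tech}
\subsection{Order ideals in a slab}
Let $\nu_e(n)$ be the number of order ideals of $\NN^e$ with at most $n$ elements. Let $\nu_e(n,k)$ be the corresponding number for the slab $\{0,\dots,k-1\}\times\NN^e$. Part (i) of the next lemma is the bound of~\cite{BPA}. We include a proof, since it comes with that of (ii).

\begin{lem}\label{lem:slab}
For each $e\ge2$ there is a constant $A_e$ with the following properties.

(i) We have $\log\nu_e(n)\le A_en^{1-1/e}$ for all $n\ge0$.

(ii) For fixed $\theta>0$ and $L=n^{1/(e+1)}\to\infty$, we have
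\[
\log\nu_e(n,\lceil\theta L\rceil)\le(A_e\theta^{1/e}+o(1))L^e .
\]
\end{lem}
\begin{proof}
For $e=2$, part (i) is the classical bound for the number of partitions. Suppose that (i) holds for $e$. We cut an order ideal of the slab into $k$ slices, of sizes $n_1,\dots,n_k$. By concavity, $\sum n_j^{1-1/e}\le k^{1/e}n^{1-1/e}$. Hence
\[
\log\nu_e(n,k)\le k\log(n+1)+A_ek^{1/e}n^{1-1/e}.
\]
As $e\ge2$, this gives (ii) for $e$.

Next let $m$ belong to an order ideal of $\NN^{e+1}$ with at most $n$ elements. Then $\prod_j(m_j+1)\le n$, so some $m_j$ is less than $L$. Thus the order ideal is determined by its intersections with $e+1$ slabs, and
\[
\nu_{e+1}(n)\le\nu_e(n,\lceil L\rceil)^{e+1}.
\]
So (ii) for $e$ implies (i) for $e+1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tail}}
By triangulating $C$, we write $P$ as a finite union of sets
\[
P_i=w_{i,0}+\NN w_{i,1}+\cdots+\NN w_{i,d}\qquad(1\le i\le l),
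\]
where $w_{i,j}\in P$ and $w_{i,1},\dots,w_{i,d}$ are linearly independent. We identify each $P_i$ with $\NN^d$. If $I$ has colength $n$, then $\pi_i=P_i\setminus I$ is an order ideal of $\NN^d$ with at most $n$ elements.

(i) The sets $\pi_i$ determine $I$. So $p(n)\le\nu_d(n)^l$, and Lemma~\ref{lem:slab}~(i) shows that the upper limit is finite.

To see that it is positive, take a linear map $\mu\colon M\to\ZZ$ which is positive on $C\setminus\{0\}$. For large $k\in\mu(M)$, the set $P\cap\{\mu=k\}$ has at least a constant times $k^r$ elements. Any subset of it, together with $P\cap\{\mu>k\}$, is an ideal of colength $O(k^d)$. Since $p$ is non-decreasing, the claim follows.

(ii) There is a constant $c_1>0$ with the following property. If $RL$ is large and $(x,t)\in P_i$ satisfies $|x|>RL$, then its coordinates $m\in\NN^d$ satisfy $\max_jm_j\ge c_1RL$. If moreover $m\in\pi_i$, then $\prod_j(m_j+1)\le L^d$, and hence
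\[
\min_j(m_j+1)\le\theta L,\qquad\theta=(c_1R)^{-1/r}.
\]
So the restriction of $h$ to $\{|x|>RL\}$ is determined by the intersections of the sets $\pi_i$ with the slabs $\{m_j<\lceil\theta L\rceil\}$, for $1\le j\le d$. By Lemma~\ref{lem:slab}~(ii) with $e=r$, the logarithm of the number of possibilities is at most
\[
ld\,(A_r\theta^{1/r}+o(1))L^r .
\]
If $R$ is sufficiently large, this is less than $\eta L^r$ for $n\gg0$. \qed

\end{document}
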